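\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\capa}{cap}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[On the spectrum of multilevel Toeplitz matrices]{On the spectrum of multilevel Toeplitz matrices on domains with irrational boundary}
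\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 15B05, 47B35; Secondary 32A60, 42A75, 81Q12.}
\keywords{Toeplitz matrix, Schmidt--Spitzer theorem, Ronkin function, non-Hermitian skin effect.}

\begin{abstract}
We determine the limiting eigenvalue distribution of non-Hermitian Toeplitz matrices $(a_{x-y})$ indexed by the lattice points of a dilated domain $N\Omega\subset\bbR^d$, $d\ge2$. Suppose that almost every normal to $\partial\Omega$ has rationally independent components, as is the case for a ball. Then for almost every analytic symbol the limit exists, does not depend on $\Omega$, and is given by the amoeba formula conjectured by Wang, Song, and Wang. For individual banded symbols we prove this after an exponentially small change of the coefficients.

For polytopes and planar convex domains the condition on the normals is also necessary. In the plane, one edge of rational slope destroys the formula on an open set of symbols.
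\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The work of Schmidt and Spitzer \cite{SS60} and Hirschman \cite{Hi67} shows that the eigenvalues of large banded Toeplitz matrices have a limiting distribution carried by finitely many analytic arcs. Much less is known about the multilevel matrices
\begin{equation}
T_N(a)=(a_{x-y})_{x,y\in\Lambda_N},\qquad \Lambda_N=N\Omega\cap\bbZ^d,\quad n=|\Lambda_N|, \label{1.1}
\end{equation}
where $\Omega\subset\bbR^d$ is a bounded Lipschitz domain and $d\ge2$. Their eigenvalues can fill two-dimensional regions. The multidimensional Szeg\H{o} theorems of Widom \cite{Wi80} and Doktorskii \cite{Do84} concern symbols without zeros, and Tilli's theorem \cite{Ti99} concerns symbols whose range has empty interior. Neither applies inside such a region.

Wang, Song, and Wang \cite{WSW24} proposed a formula for the limit, recalled in \eqref{1.4} below. On heuristic and numerical grounds they predicted that it holds for every generic shape, for instance for a disc. On the other hand, Zhang, Yang, and Fang \cite{ZYF22} observed spectra that depend on the shape. Xiong, Xing, and Hu \cite{XXH24} proposed different formulas for parallelograms, and list both the existence of the limit and its dependence on the geometry as unresolved. We know of no rigorous result for generic shapes. In this paper we identify the relevant notion of a generic shape and answer both questions on such shapes for almost every analytic symbol.

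Some notation is required first. Fix $0<\rho<\infty$ and put $B=\{\mu\in\bbR^d\,|\,|\mu|<\rho\}$. Let $\cA_\rho$ be the space of functions $a(\zeta)=\sum_{k\in\bbZ^d}a_ke^{k\cdot\zeta}$ holomorphic for $\Re\zeta\in B$, with locally uniform convergence. We write $a_\mu(\theta)=a(\mu+i\theta)$ and denote by $\langle\,\cdot\,\rangle$ the mean value over $\bbT^d=(\bbR/2\pi\bbZ)^d$. The Ronkin function of $b\in\cA_\rho$ is
\begin{equation}
R_b(\mu)=\langle\ln|b_\mu|\rangle,\quad \mu\in B. \label{1.2}
\end{equation}
We put
\begin{equation}
\phi_a(E)=\inf_{\mu\in B}R_{a-E}(\mu),\quad E\in\bbC,\qquad \omega_a=\frac1{2\pi}\Delta\phi_a. \label{1.3}
\end{equation}
If $\omega(A)$ denotes the normalized eigenvalue counting measure of a matrix $A$, the \emph{amoeba formula} is the statement
\begin{equation}
\omega(T_N(a))\to\omega_a\ \text{ weakly as $N\to\infty$}. \label{1.4}
\end{equation}
In \cite{WSW24} the symbol is a Laurent polynomial and $B$ is replaced by $\bbR^d$. The restriction of $\mu$ for exponentially decaying coefficients appears in \cite{GFHW26}.

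We call $\Omega$ \emph{irrational} if the normal $\nu(p)$ satisfies $k\cdot\nu(p)\ne0$ for all $k\in\bbZ^d\setminus\{0\}$ at almost every $p\in\partial\Omega$. Balls and ellipsoids are irrational, and so is almost every rotation of any $\Omega$. We say that $\Omega$ has a \emph{rational ruling} if, near some boundary point, it coincides with a set invariant under translation by $\bbR k$ for some $k\in\bbZ^d\setminus\{0\}$.

Let $\xi_k$, $k\in\bbZ^d$, be independent standard complex Gaussians. A property holds for \emph{almost every} $a\in\cA_\rho$ if, for every $a^0\in\cA_\rho$ and every $\delta>0$, it holds almost surely for the symbol with coefficients
\begin{equation}
a_k=a^0_k+\delta\lambda_k\xi_k,\qquad \lambda_k=(1+|k|)^de^{-\rho|k|}. \label{1.5}
\end{equation}
Such a property is prevalent in the sense of \cite{HSY92}, and in particular it holds on a dense set.

Our main result is the following.

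\begin{theorem}\label{t1.1}
Let $d\ge2$ and let $\Omega\subset\bbR^d$ be a bounded Lipschitz domain.\\
$(i)$ If $\Omega$ is irrational, then for almost every $a\in\cA_\rho$ the amoeba formula \eqref{1.4} holds, and
\begin{equation}
\lim_{N\to\infty}\frac1n\ln|\det(T_N(a)-E)|=\phi_a(E)\ \text{ for a.e.\ $E\in\bbC$}. \label{1.6}
\end{equation}
$(ii)$ Let $\Omega$ be irrational and let $a$ be any Laurent polynomial whose Newton polytope contains $0$ in its interior. Take the infimum in \eqref{1.3} over $\bbR^d$. Then for every sufficiently large $c$,
\begin{equation}
\lim_{N\to\infty}\frac1{2n}\ln\det\big((T_N(a)-E)^*(T_N(a)-E)+e^{-2cN}\big)=\phi_a(E) \label{1.7}
\end{equation}
for a.e.\ $E$. Moreover, the eigenvalue distributions of the Toeplitz matrices $(a_{x-y}+e^{-cN}\xi_{x-y})_{x,y\in\Lambda_N}$ converge almost surely to $\omega_a$.\\
$(iii)$ If $\Omega$ has a rational ruling, then for all $a$ in a nonempty open subset of $\cA_\rho$ no subsequence of $\omega(T_N(a))$ converges to $\omega_a$.\\
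$(iv)$ Let $\Omega$ be a convex polytope or a planar convex domain. Then \eqref{1.4} holds for almost every $a\in\cA_\rho$ if and only if $\Omega$ is irrational. In the plane this means that $\partial\Omega$ contains no segment of rational or infinite slope.
\end{theorem}

In $(i)$ the symbol is chosen once and does not depend on $N$. The matrices are exactly those in \eqref{1.1}, with no disorder in the bulk or on the boundary. We do not prove \eqref{1.4} for a prescribed, unperturbed Laurent polynomial. Remark \ref{r4.3} describes what is missing in that case.

Our argument has a parallel in the work of Batchenko and Gesztesy \cite{BG05}. They locate the spectrum of non-self-adjoint algebro-geometric Jacobi operators by expressing the growth rate of a solution as the mean value of the logarithm of a quasi-periodic function. That mean value alone then decides whether bounded solutions exist. In our problem the quasi-periodicity comes from the boundary. Along an irrational normal the symbol is a quasi-periodic function, and the mean value of its logarithmic modulus is $R_b$. Comparing growth rates shows that solutions of a slightly overdetermined half-space problem force $R_b$ to have nonzero normal slope. At a smooth minimum of $R_b$ such solutions are therefore absent in all irrational directions at once.

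The half-space argument draws on the theory of mean motions \cite{JT45}, on analytic functions on ordered groups \cite{HL61}, and on the Coburn--Douglas theory of almost periodic Wiener--Hopf operators \cite{CD69}. The passage from regularized to actual determinants is in the spirit of \'Sniady \cite{Sn02}; see \cite{Ba25} for exponentially small noise when $d=1$. To carry it out within the class of Toeplitz matrices we use the capacity method of Gurvits \cite{Gu08} and of Anari and Oveis Gharan \cite{AO17}. The deformation in the proof of $(iii)$ is modeled on Melin and Sj\"ostrand \cite{MS02}.

Section \ref{s2} collects background and proves the upper bound. Section \ref{s3} treats half-space solutions and counts small singular values. Section \ref{s4} proves Theorem \ref{t1.1}. Appendix \ref{sA} concerns the differentiability of $R_b$, and Appendix \ref{sB} contains the capacity inequality.

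\section{Toeplitz Matrices, Ronkin Functions, and Regularized Determinants}\label{s2}

Throughout, $d\ge2$, $c_1=\rho\diam\Omega$, and $C$ denotes constants independent of $N$. Note that $n\sim|\Omega|N^d$. For a function $w$ on $\bbT^d$, the matrix $T_N(w)$ is formed from its Fourier coefficients.

For $b\ne0$ the function $R_b$ is finite and convex \cite{PR04}. By Kiselman's minimum principle \cite{Ki78}, $\phi_a$ is subharmonic. If $|E|>\sum_k|a_k|$, then $R_{a-E}$ is constant near $\mu=0$, so that $\phi_a(E)=R_{a-E}(0)=\ln|E|+O(1/|E|)$. Hence $\omega_a$ is a compactly supported probability measure with logarithmic potential $\phi_a$.

Logarithmic potentials of probability measures on a fixed compact set are bounded in $L^2_{\rm loc}$. For $n\times n$ matrices $A_N$ of bounded norm, a.e.\ convergence of $n^{-1}\ln|\det(A_N-E)|$ to $\phi_a$ therefore implies convergence in $L^1_{\rm loc}$. The latter is equivalent to $\omega(A_N)\to\omega_a$.

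For a matrix $A$ indexed by $\Lambda_N$, with singular values $s_j$, and for $\tau>0$, put
\begin{equation}
\cD(A,\tau)=\tfrac12\ln\det(A^*A+\tau^2)=\tfrac12\sum_j\ln(s_j^2+\tau^2)\ge\ln|\det A|. \label{2.1}
\end{equation}
For $\mu\in B$ let $A^\mu=(e^{\mu\cdot(x-y)}A_{x,y})$. Then $T_N(b)^\mu=T_N(b_\mu)$ and $\|A^\mu\|\le e^{c_1N}\|A\|$. The Cauchy--Binet formula gives
\[
e^{2\cD(A,\tau)}=\sum_{|I|=|J|}\tau^{2|I|}|\det A_{I^c,J^c}|^2.
\]
Passing to $A^\mu$ multiplies each minor by a factor between $e^{-c_1N|I|}$ and $e^{c_1N|I|}$. Thus
\begin{equation}
\cD(A^\mu,\tau e^{-c_1N})\le\cD(A,\tau)\le\cD(A^\mu,\tau e^{c_1N}). \label{2.2}
\end{equation}

We use two classical facts about continuous $w\ge0$:
\begin{equation}
\ln\det T_N(w)\ge n\langle\ln w\rangle,\qquad \lim_{N\to\infty}\frac1n\ln\det T_N(w)=\langle\ln w\rangle\ \text{ if $w>0$}. \label{2.3}
\end{equation}
For the first, view orthonormal eigenvectors as trigonometric polynomials $u_j$, and sum Jensen's inequalities $\ln\langle w|u_j|^2\rangle\ge\langle|u_j|^2\ln w\rangle$, using $\sum_j|u_j|^2=n$. The second is Szeg\H{o}'s first limit theorem.

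\begin{lemma}\label{l2.1}
Let $b\in\cA_\rho$, $c>c_1$, and $\|Y_N\|\le e^{-cN}$ for large $N$. Then
\[
\limsup_{N\to\infty}n^{-1}\cD(T_N(b)+Y_N,e^{-cN})\le\inf_BR_b.
\]
\end{lemma}
\begin{proof}
Fix $\mu\in B$ and $\tau>0$, and put $A=T_N(b_\mu)$. Since $\|Y_N^\mu\|\to0$, \eqref{2.2} gives $\cD(T_N(b)+Y_N,e^{-cN})\le\cD(A,\tau)+o(n)$. As $A^*A\le T_N(|b_\mu|^2)$, the upper limit is at most $\frac12\langle\ln(|b_\mu|^2+\tau^2)\rangle$ by \eqref{2.3}. Let $\tau\downarrow0$.
\end{proof}

The matching lower bound will be proved under the following assumption.

\begin{hypothesis}\label{h2.2}
The symbol $b\in\cA_\rho$ is nonzero, and $R_b$ is differentiable on $B$ and attains its infimum there. For a.e.\ $\mu\in B$, zero is a regular value of $b_\mu\colon\bbT^d\to\bbR^2$.
\end{hypothesis}

\begin{lemma}\label{l2.3}
$(i)$ For almost every $a\in\cA_\rho$, the symbol $a-E$ satisfies Hypothesis \ref{h2.2} for a.e.\ $E$.\\
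$(ii)$ Let $a$ be as in Theorem \ref{t1.1}\,$(ii)$ and let $\rho$ be large. Then for every $E$ the minimum of $R_{a-E}$ over $\bbR^d$ is attained in $B$, and $a-E$ satisfies Hypothesis \ref{h2.2} for a.e.\ $E$.
\end{lemma}
\begin{proof}
For any $a$, the condition on regular values holds for a.e.\ $E$ by the theorems of Sard and Fubini. Differentiability is proved in Lemma \ref{lA.2}. It remains to consider the minimum.

$(i)$ Fix $E$ and put $t=\rho-|\mu|$. Write $\mu=|\mu|u$ with $|u|=1$ and choose $k$ within $\sqrt d$ of $u/t$. Then $\lambda_ke^{k\cdot\mu}\ge C^{-1}t^{-d}$. So the Gaussian variable $a_\mu(\theta)-E$ has standard deviation at least $C^{-1}t^{-d}$, and $\bbE|a_\mu(\theta)-E|^{-1}\le Ct^d$. By Jensen's inequality,
\[
\bbE\int_Be^{-R_{a-E}(\mu)}(\rho-|\mu|)^{-d}\,d\mu<\infty.
\]
If the infimum is not attained, the open convex set $\{R_{a-E}<R_{a-E}(0)+1\}$ has a point of $\partial B$ in its closure. It then contains a truncated open cone with vertex at that point, and the integral diverges. This event thus has probability zero, and Fubini's theorem gives $(i)$.

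$(ii)$ If $|E|>\sum_k|a_k|$, then $\mu=0$ is a minimizer. Otherwise $R_{a-E}(0)\le\ln(2\sum_k|a_k|)$, while $R_{a-E}(\mu)\ge\ln|a_k|+k\cdot\mu$ for each vertex $k$ of the Newton polytope \cite{PR04}. This bounds the minimizers uniformly.
\end{proof}

\section{Half-Space Solutions and Small Singular Values}\label{s3}

This section is deterministic. We fix $0\ne b\in\cA_\rho$ and a point $\mu\in B$ at which $R_b$ is differentiable. Let $L$ be the convolution operator on $\ell^2(\bbZ^d)$ with symbol $b_\mu$.

\begin{lemma}\label{l3.1}
Let $\nu$ be a unit vector with rationally independent components, $s\in\bbR$, and $\eta>0$. Suppose that $0\ne f\in\ell^2(\bbZ^d)$ is supported in $\{x\cdot\nu\ge s\}$ and that $h=Lf$ is supported in $\{x\cdot\nu\le s-\eta\}$. Then $-\nu\cdot\nabla R_b(\mu)\ge\eta$.
\end{lemma}
\begin{proof}
Put $f_z(\theta)=\sum_xf(x)e^{-zx\cdot\nu+ix\cdot\theta}$ and define $h_z$ likewise. For $y$ in some interval $(0,y_0)$, both $f_y$ and $h_y$ lie in $L^2(\bbT^d)$ and
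\begin{equation}
h_y=b_{\mu-y\nu}f_y. \label{3.1}
\end{equation}

We first show that $f_y\ne0$ a.e. Choose finite truncations $f^{(j)}\to f$ with $\sum_j\|f^{(j+1)}-f^{(j)}\|<\infty$. By Fubini's theorem, for a.e.\ $\theta$ the entire functions $z\mapsto f^{(j)}_z(\theta)$ converge in $L^1_{\rm loc}(\{\Re z>0\})$, hence locally uniformly, to a holomorphic function $F_\theta$. One has $F_\theta(y)=f_y(\theta)$ a.e.\ and $F_\theta(z+it)=F_{\theta-t\nu}(z)$. The set $\{\theta\,|\,F_\theta\equiv0\}$ is invariant under the ergodic flow $\theta\mapsto\theta-t\nu$ and is not of full measure, so it is null. For the remaining $\theta$ one has $F_{\theta-t\nu}(y)\ne0$ for a.e.\ $t$. Fubini's theorem gives the claim.

Next we compare growth rates. Let $0<q\le1$. If $f$ has finite support, the function $z\mapsto\langle|e^{sz}f_z|^q\rangle$ is subharmonic and depends only on $y=\Re z$. It is thus convex in $y$. It is also bounded as $y\to+\infty$, and hence nonincreasing. By truncation, $e^{qsy}\langle|f_y|^q\rangle$ is nonincreasing on $(0,y_0)$ for general $f$. The same argument with $y\to-\infty$ shows that $e^{q(s-\eta)y}\langle|h_y|^q\rangle$ is nondecreasing. By \eqref{3.1},
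\begin{equation}
q^{-1}\ln\big\langle|b_{\mu-y\nu}|^q\,w_{q,y}\big\rangle-\eta y,\qquad w_{q,y}=|f_y|^q/\langle|f_y|^q\rangle, \label{3.2}
\end{equation}
is nondecreasing on $(0,y_0)$.

Now let $q\downarrow0$. Since $f_y\ne0$ a.e., $w_{q,y}\to1$ in $L^2$. The logarithm of the modulus of a nonzero real-analytic function on $\bbT^d$ lies in $L^2$, so $(|b_{\mu-y\nu}|^q-1)/q\to\ln|b_{\mu-y\nu}|$ in $L^2$. As $\langle w_{q,y}\rangle=1$, the expression \eqref{3.2} converges to $R_b(\mu-y\nu)-\eta y$. This function is therefore nondecreasing, and we differentiate it at $y=0$.
\end{proof}

A half-space with irrational normal can be enlarged by a layer of small width $\eta$ at the cost of only $O(\eta)$ lattice points per unit area. This turns Lemma \ref{l3.1} into a counting result.

\begin{theorem}\label{t3.2}
Let $\Omega$ be irrational. Assume that zero is a regular value of $b_\mu$ and that $|\nabla R_b(\mu)|<\eta\le1$. Let $m_N$ be the number of singular values of $T_N(b_\mu)$ in $[0,N^{-2}]$. Then
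\begin{equation}
\limsup_{N\to\infty}N^{1-d}m_N\le C_\Omega\,\eta, \label{3.3}
\end{equation}
where $C_\Omega$ depends only on $\Omega$.
\end{theorem}
\begin{proof}
Let $\sigma$ be surface measure on $\partial\Omega$. Balls of radius $r\le\diam\Omega$ centered on $\partial\Omega$ have $\sigma$-measure at least $C^{-1}r^{d-1}$. Hence, if $1\le t\le N\diam\Omega$ and $g\ge0$ is supported on lattice points within distance $t$ of $N\partial\Omega$, then
\begin{equation}
\sum_xg(x)\le C(N/t)^{d-1}\int_{\partial\Omega}\ \sum_{|x-Np|\le2t}g(x)\,d\sigma(p). \label{3.4}
\end{equation}
In particular, there are at most $CtN^{d-1}$ such points. For a.e.\ $p$ the boundary is differentiable at $p$ and the inner normal $\nu=\nu(p)$ has rationally independent components. We call such $p$ good. For good $p$ and large $N$, the set $N(\Omega-p)$ contains any given compact subset of $\{x\cdot\nu>0\}$ and misses any given compact subset of $\{x\cdot\nu<0\}$.

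\emph{Step 1: the outer layer.} Let $S_N=\{x\in\bbZ^d\setminus\Lambda_N\,|\,\dist(x,N\Omega)\le\eta\}$ and
\[
m(t,\nu)=\sup_{y\in\bbR^d}\#\{x\in\bbZ^d\,|\,|x-y|\le2t,\ |(x-y)\cdot\nu|\le2\eta\}\le Ct^{d-1}.
\]
By \eqref{3.4} and Fatou's lemma, for each $t\ge1$,
\[
\limsup_{N\to\infty}N^{1-d}|S_N|\le Ct^{1-d}\int_{\partial\Omega}m(t,\nu(p))\,d\sigma(p).
\]
Suppose, say, that $|\nu_d|\ge d^{-1/2}$. The condition $|(x-y)\cdot\nu|\le2\eta$ confines $\sum_{j<d}x_j\nu_j/\nu_d$ to an interval of length $4\sqrt d\,\eta$ modulo $1$, and leaves boundedly many choices of $x_d$. Since $\nu_1/\nu_d$ is irrational, Weyl's equidistribution theorem gives $\limsup_{t\to\infty}t^{1-d}m(t,\nu)\le C\eta$, with $C$ depending only on $d$. A second use of Fatou's lemma yields
\begin{equation}
\limsup_{N\to\infty}N^{1-d}|S_N|\le C_\Omega\,\eta. \label{3.5}
\end{equation}

Consider the span of the right singular vectors counted by $m_N$, extended by zero to $\bbZ^d$. Let $\cK_N$ be the subspace on which $Lf=0$ on $S_N$. Then $m_N\le|S_N|+\dim\cK_N$, and
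\begin{equation}
\|Lf\|_{\ell^2(\Lambda_N\cup S_N)}\le N^{-2}\|f\|,\quad f\in\cK_N. \label{3.6}
\end{equation}
The diagonal of the orthogonal projection onto $\cK_N$ is
\[
g_N(x)=\max\{|f(x)|^2\,|\,f\in\cK_N,\ \|f\|\le1\}.
\]
It suffices to prove that $\dim\cK_N=\sum_xg_N(x)=o(N^{d-1})$.

\emph{Step 2: the interior.} Let $x\in\Lambda_N$ with $\ell=\dist(x,N\partial\Omega)\ge1$, and put $\eps=\ell^{-2/3}$. Write
\[
1=wb_\mu+r,\qquad w=\frac{\overline{b_\mu}}{|b_\mu|^2+\eps^2},\quad r=\frac{\eps^2}{|b_\mu|^2+\eps^2}.
\]
Since zero is a regular value, the set $\{|b_\mu|\le u\}$ has measure $O(u^2)$, whence $\|r\|_2\le C\eps$. Also $|w|\le\eps^{-1}$ and the fourth derivatives of $w$ are $O(\eps^{-5})$. So the Fourier coefficients $\hat w(k)$ with $|k|\ge\ell$ have $\ell^2$-norm at most $C\ell^{-4}\eps^{-5}$. For a unit vector $f\in\cK_N$, the identity $f=\hat w*Lf+\hat r*f$ and \eqref{3.6} give
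\[
|f(x)|\le\eps^{-1}N^{-2}+C\ell^{-4}\eps^{-5}+C\eps\le C\ell^{-2/3}.
\]
Thus $g_N(x)\le C\ell^{-4/3}$. Summing over dyadic layers, the points with $\ell>t$ contribute at most $Ct^{-1/3}N^{d-1}$ to $\sum_xg_N(x)$.

\emph{Step 3: the boundary.} Fix $t\ge1$ and a good point $p$. We claim that
\begin{equation}
\max_{|x-Np|\le2t}g_N(x)\to0\ \text{ as $N\to\infty$}. \label{3.7}
\end{equation}
Otherwise, along a subsequence, there are unit vectors $f_N\in\cK_N$ and points $x_N$ such that $|f_N(x_N)|$ is bounded below, $Np-x_N$ converges to some $y\in\bbR^d$, and $f_N(\cdot+x_N)$ converges weakly to some $f\in\ell^2(\bbZ^d)$. Then $f(0)\ne0$. Put $s=y\cdot\nu$. If $x\cdot\nu<s$, then $x+x_N\notin\Lambda_N$ for large $N$, so $f(x)=0$. If $x\cdot\nu>s-\eta$, then $x+x_N\in\Lambda_N\cup S_N$ for large $N$, so $(Lf)(x)=0$ by \eqref{3.6}. Lemma \ref{l3.1} now gives $|\nabla R_b(\mu)|\ge\eta$, a contradiction.

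By \eqref{3.4}, \eqref{3.7}, and dominated convergence, the points within distance $t$ of $N\partial\Omega$ contribute $o(N^{d-1})$. We combine this with Step 2 and let $t\to\infty$.
\end{proof}

\begin{theorem}\label{t3.3}
Let $\Omega$ be irrational and assume Hypothesis \ref{h2.2}. Let $c>0$, $c'>c_1$, and $\|Y_N\|\le e^{-c'N}$ for large $N$. Then
\begin{equation}
\liminf_{N\to\infty}n^{-1}\cD(T_N(b)+Y_N,e^{-cN})\ge\min_BR_b. \label{3.8}
\end{equation}
\end{theorem}
\begin{proof}
Let $0<\eta\le1$. A differentiable convex function is $C^1$, so there is a point $\mu$ near a minimizer of $R_b$ to which Theorem \ref{t3.2} applies. Let $A=T_N(b_\mu)$, with singular values $s_j$, and let $H$ be the block of $L$ from $\Lambda_N$ to its complement. Then $T_N(|b_\mu|^2)=A^*A+H^*H$, and \eqref{2.3} gives
\[
2nR_b(\mu)\le\ln\det(A^*A+N^{-6}+H^*H)\le2\cD(A,N^{-3})+\ln\det(I+N^6H^*H).
\]
The norm $\|H\delta_x\|$ decays exponentially in $\dist(x,N\partial\Omega)$. By Hadamard's inequality the last term is thus $O(N^{d-1}\ln^2N)$. The singular values $s_j\le N^{-2}$ contribute negatively to $\cD(A,N^{-3})$, and so
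\[
\sum_{s_j>N^{-2}}\ln s_j\ge\cD(A,N^{-3})-nN^{-2}\ge nR_b(\mu)-o(n).
\]
For large $N$ we have $\|Y_N^\mu\|\le N^{-3}$. Adding $Y_N^\mu$ therefore leaves each $s_j>N^{-2}$ at least as large as $(1-N^{-1})s_j$. By \eqref{2.2},
\begin{align*}
\cD(T_N(b)+Y_N,e^{-cN})&\ge\cD(A+Y_N^\mu,e^{-(c+c_1)N})\\
&\ge nR_b(\mu)-(c+c_1)Nm_N-o(n).
\end{align*}
Now use \eqref{3.3} and let $\eta\downarrow0$.
\end{proof}

\section{Spectra of Toeplitz Matrices on Irrational and Rationally Ruled Domains}\label{s4}

To remove the regularization in \eqref{3.8} we show that Toeplitz perturbations suffice to lift the small singular values of an arbitrary matrix, up to an exponential loss.

\begin{lemma}\label{l4.1}
There is $C_0$, depending only on $\Omega$, with the following property. For all large $N$, every $n\times n$ matrix $A$, and every $\eps>0$, the matrix $X=(\eps\xi_{x-y})_{x,y\in\Lambda_N}$ satisfies
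\begin{equation}
\bbP\big(\ln|\det(A+X)|<\cD(A,\eps e^{-C_0N})-N^{d-1/4}\big)\le e^{-N}. \label{4.1}
\end{equation}
\end{lemma}
\begin{proof}
Put $\ell=\lceil N\diam\Omega\rceil$, $K=4d\ell$, and $M=K^d$. Let $\Theta\subset\bbT^d$ be the grid of $M$ points with spacing $2\pi/K$, and let $V=(e^{ix\cdot\theta})_{x\in\Lambda_N,\theta\in\Theta}$. The discrete Fourier transform is unitary and $K>2\ell$. So $X$ has the law of $\eps M^{-1/2}V\diag(\gamma_\theta)V^*$, with independent standard complex Gaussians $\gamma_\theta$. Each $\gamma_\theta$ multiplies a matrix of rank one, and hence
\[
\det(A+X)=\sum_{S\subset\Theta}c_S\prod_{\theta\in S}\gamma_\theta.
\]

Let $V_Y$ consist of the columns of $V$ indexed by $Y\subset\Theta$. We first claim that
\begin{equation}
\|V_Y^*f\|\ge\beta\|f\|\ \text{ if $|Y|\ge M/2$},\qquad \beta=2^{-dK}n^{-1/2}. \label{4.2}
\end{equation}
The distances from one $K$th root of unity to the others have product $K$. So the Lagrange basis polynomials for any $\ell+1$ of these roots are bounded by $2^K/K$ on the unit circle. Consequently, a polynomial of degree at most $\ell$ with a coefficient of modulus $h$ has modulus at least $2^{-K}h$ at all but at most $\ell$ of the roots. Applying this in each variable in turn gives $|V^*f|\ge2^{-dK}\|f\|_\infty$ outside a proportion $d\ell/K=1/4$ of $\Theta$. This proves \eqref{4.2}.

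Suppose that $A$ is invertible and put $G=\frac12\eps M^{-1/2}V^*A^{-1}V$. Then $c_S=2^{|S|}\det A\det G_{S,S}$. Let $W$ be a positive diagonal $M\times M$ matrix, scaled so that $1$ is a median of its diagonal entries. Let $Y$ and $Z$ index the entries that are $\ge1$ and $\le1$, respectively. The $Y\times Z$ block of $WGW^{-1}$ equals
\[
\tfrac12\eps M^{-1/2}(W_{Y,Y}V_Y^*)\,A^{-1}\,(W_{Z,Z}^{-1}V_Z^*)^*.
\]
Both matrices in parentheses are bounded below by $\beta$, by \eqref{4.2}. So the $n$ largest singular values of $WGW^{-1}$ dominate those of $\frac12\eps M^{-1/2}\beta^2A^{-1}$. Lemma \ref{lB.1} now yields
\begin{equation}
\max_S2^{-|S|}|c_S|\ge e^{\cD(A,\tau)-1},\qquad \tau=\tfrac12\eps M^{-3/2}\beta^2\ge\eps e^{-C_0N}. \label{4.3}
\end{equation}
By continuity, \eqref{4.3} also holds for singular $A$.

Finally, let $0<s\le1/4$. Parseval's identity for the binomial series gives
\[
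\frac1{2\pi}\int_0^{2\pi}|u+ve^{i\psi}|^{-s}d\psi\le\frac{\Gamma(1-s)}{\Gamma(1-s/2)^2}\max(|u|,|v|)^{-s}\le e^{Cs^2}\max(|u|,|v|)^{-s}.
\]
Moreover, $\bbE|\gamma_\theta|^{-s}\le2^s$. We integrate one variable at a time, keeping the coefficient of $\gamma_\theta$ if $\theta\in S$ and the constant term otherwise. For every $S$ this gives
\[
\bbE|\det(A+X)|^{-s}\le e^{Cs^2M}\big(2^{-|S|}|c_S|\big)^{-s}.
\]
Take $s=N^{-1/2}$. By \eqref{4.3} and Markov's inequality, the probability in \eqref{4.1} is at most $\exp(CN^{d-1}-N^{d-3/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.1}\,$(i)$ and $(ii)$]
$(i)$ Let $a$ be given by \eqref{1.5}. The upper bound in \eqref{1.6} follows from Lemma \ref{l2.1}. For the lower bound we split off a small independent part of $T_N(a)$ itself.

Put $\eps_N=e^{-(c_1+2)N}$ and $r_k=\eps_N/(\delta\lambda_k)$. For large $N$ one has $r_k\le1$ for all $k\in\Lambda_N-\Lambda_N$. With an independent copy $(\xi'_k)$ of $(\xi_k)$, define
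\[
\xi''_k=r_k\xi_k+(1-r_k^2)^{1/2}\xi'_k,\qquad X_N=(\eps_N\xi''_{x-y})_{x,y\in\Lambda_N}.
\]
The $\xi''_k$ are independent standard complex Gaussians, uncorrelated with the variables $\delta\lambda_k\xi_k-\eps_N\xi''_k$. Hence $X_N$ is independent of $T_N(a)-X_N$.

Fix $E$ and apply Lemma \ref{l4.1} conditionally on $A=T_N(a-E)-X_N$. By the Borel--Cantelli lemma, almost surely for large $N$ we have $\|X_N\|\le e^{-(c_1+1)N}$ and
\[
\ln|\det T_N(a-E)|\ge\cD\big(T_N(a-E)-X_N,\eps_Ne^{-C_0N}\big)-N^{d-1/4}.
\]
By Fubini's theorem this holds almost surely for a.e.\ $E$. Lemma \ref{l2.3}\,$(i)$ and Theorem \ref{t3.3} then give \eqref{1.6}, and \eqref{1.4} follows as explained in Section \ref{s2}.

$(ii)$ Choose $\rho$ as in Lemma \ref{l2.3}\,$(ii)$ and let $c>c_1$. Then \eqref{1.7} follows from Lemma \ref{l2.1} and Theorem \ref{t3.3} with $Y_N=0$. Let $X_N=(e^{-cN}\xi_{x-y})$ and $c_1<c'<c$. Almost surely $\|X_N\|\le e^{-c'N}$ for large $N$. So the upper limit of $n^{-1}\ln|\det(T_N(a-E)+X_N)|$ is at most $\phi_a(E)$, by Lemma \ref{l2.1}. By Lemma \ref{l4.1} with $A=T_N(a-E)$ and Theorem \ref{t3.3}, almost surely the lower limit is at least $\phi_a(E)$ for a.e.\ $E$.
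\end{proof}

We turn to the converse. A rational ruling allows a similarity transformation that is not diagonal, and this improves on Lemma \ref{l2.1}.

\begin{theorem}\label{t4.2}
Suppose that $\Omega$ has a rational ruling. Then there are a Laurent polynomial $b^\star$ and $\eps_0>0$ such that, for all $b$ in a neighborhood of $b^\star$ in $\cA_\rho$,
\begin{equation}
\limsup_{N\to\infty}n^{-1}\ln|\det T_N(b)|\le\inf_BR_b-\eps_0. \label{4.4}
\end{equation}
\end{theorem}
\begin{proof}
After a change of variables in ${\rm GL}_d(\bbZ)$ the ruling is parallel to $e_1$. This turns $B$ into an ellipsoid, which does not affect the argument. Write $x=(x_1,x')$. There are an interval $[\alpha,\beta]$, a ball $U\subset\bbR^{d-1}$, and a set $\Omega'$ such that $\Omega$ agrees with $\bbR\times\Omega'$ on $[\alpha,\beta]\times U$, and the indicator of $\Omega'$ is not a.e.\ constant on $U$. Choose a real $\psi\in C_0^\infty(U)$ with $\int_{\Omega'}\nabla\psi\ne0$, and put
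\[
\chi(x)=\big((x_1-\alpha)(\beta-x_1)\big)_+\psi(x'),\qquad v=|\Omega|^{-1}\int_\Omega\nabla\chi\,dx.
\]
Then $v_1=0$, and we may assume $v_2\ne0$. We take
\begin{equation}
b^\star(i\theta)=\cos\theta_2+i\sin\theta_1\sin\theta_2. \label{4.5}
\end{equation}
Below, $b$ ranges over a neighborhood of $b^\star$ on which the Fourier coefficients obey a uniform bound $|b_m|\le Ce^{-|m|/C}$.

\emph{Step 1: the similarity.} Let $l=\lceil N\alpha\rceil$, $r=\lfloor N\beta\rfloor$, and
\[
\tilde\kappa(x)=N^{-1}(x_1-l)(r-x_1)\psi(x'/N).
\]
Put $\kappa=\tilde\kappa$ on the slab $l<x_1\le r$ and $\kappa=0$ elsewhere. Then $\kappa$ is Lipschitz, uniformly in $N$. Define $K\delta_x=\kappa(x)\delta_{x+e_1}$. This operator commutes with the projection onto $\ell^2(\Lambda_N)$ and with the projection $P$ onto the slab. For the shifts $S^m\delta_x=\delta_{x+m}$ and $\ad_K=[K,\cdot\,]$ we claim
\begin{equation}
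\|\ad_K^j(S^m)\|\le3\prod_{i=0}^{j-1}C(|m|+i),\quad j\ge1. \label{4.6}
\end{equation}

We may assume $m\ne0$. The off-diagonal blocks of $S^m$ with respect to $P$ contribute $K^jS^m(I-P)$ and $\pm(I-P)S^mK^j$. These are weighted shifts whose weights are products of $j$ values of $\kappa$, taken within distances $|m|+1,\dots,|m|+j$ of a zero of $\kappa$. So each is bounded by the product in \eqref{4.6}.

The block $PS^mP$ contributes the compression to the slab of the weighted shift $\delta_x\mapsto p_j(x)\delta_{x+m+je_1}$, where $p_0=1$ and
\[
p_{j+1}(x)=\big[\tilde\kappa(x+m+je_1)-\tilde\kappa(x)\big]p_j(x)-\tilde\kappa(x)\big[p_j(x+e_1)-p_j(x)\big].
\]
This contribution vanishes unless $|m_1|,j\le CN$. For fixed $x'$, $p_j$ is a polynomial in $x_1$ of degree at most $2j$. Let $\|p_j\|$ be its maximum on the complex disc $|x_1|\le(|\alpha|+|\beta|)N$. On this disc the first bracket is $O(|m|+j)$ and $\tilde\kappa=O(N)$. By Bernstein's inequality the second bracket is $O(j\|p_j\|/N)$. Hence $\|p_{j+1}\|\le C(|m|+j)\|p_j\|$, which proves \eqref{4.6}.

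It follows that $\|e^{tK}S^me^{-tK}\|\le3(1-C|t|)^{-|m|}$ for small $t\in\bbC$. Restrict $K$ to $\ell^2(\Lambda_N)$ and let $T=T_N(b)$. Then $T_t=e^{tK}Te^{-tK}$ is bounded on a fixed disc $|t|\le t_0$, uniformly in $N$ and $b$. By Cauchy's estimates, $T_t=T+t[K,T]+O(|t|^2)$ uniformly in norm.

\emph{Step 2: the determinant.} Let $\tau=C|t|$ with $C$ large, and $Q=T^*T+\tau^2$. Then $T_t^*T_t\le Q+2\Re(tT^*[K,T])$. Since $\det T_t=\det T$, concavity of $\ln\det$ gives
\[
\ln|\det T|\le\cD(T,\tau)+\Re\big(t\tr(Q^{-1}T^*[K,T])\big).
\]
We have $[K,S^m]\delta_x=(\kappa(x+m)-\kappa(x))\delta_{x+m+e_1}$, and the average of $\kappa(x+m)-\kappa(x)$ over $\Lambda_N$ tends to $m\cdot v$. To evaluate the trace, approximate $Q^{-1}$ in norm by polynomials in $T^*T$, and approximate $b$ by Laurent polynomials. The resulting banded matrices agree with their infinite-volume versions outside $O(N^{d-1})$ rows. Together with \eqref{2.3}, this bounds the left-hand side of \eqref{4.4} by
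\[
\Phi_t(b)=\tfrac12\big\langle\ln(|b|^2+\tau^2)\big\rangle+\Re\bigg(t\bigg\langle\frac{e^{i\theta_1}\,\overline b\,(v\cdot\nabla_\zeta b)}{|b|^2+\tau^2}\bigg\rangle\bigg),
\]
where the functions are evaluated at $\zeta=i\theta$.

\emph{Step 3: the gain.} The symbol $b^\star$ is even, so $R_{b^\star}$ is minimal at $0$. Zero is a regular value of \eqref{4.5}, so the first term of $\Phi_t(b^\star)$ equals $R_{b^\star}(0)+O(\tau^2|\ln\tau|)$. The winding number of $b^\star$ in the variable $\theta_2$ is $\sgn\sin\theta_1$, and $1/|b^\star|$ is integrable. As $t\to0$, the mean value in the second term therefore tends to
\[
v_2\langle e^{i\theta_1}\sgn\sin\theta_1\rangle=2iv_2/\pi\ne0.
\]
Thus we can fix a small $t\ne0$ with $\Phi_t(b^\star)<R_{b^\star}(0)$.

As $b\to b^\star$ one has $\Phi_t(b)\to\Phi_t(b^\star)$. Also $\ln|b|\to\ln|b^\star|$ in $L^1_{\rm loc}$, so the convex functions $R_b$ converge locally uniformly. Hence
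\[
R_b(\mu)\ge2R_b(\mu/2)-R_b(0)\ge R_{b^\star}(0)-o(1)
\]
uniformly in $\mu\in B$. This proves \eqref{4.4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.1}\,$(iii)$ and $(iv)$]
For $a$ near $b^\star$, \eqref{4.4} applies to $b=a-E$ for all $E$ in a disc around $0$. So no subsequence of the potentials converges to $\phi_a$ in $L^1_{\rm loc}$. This is $(iii)$.

If $\Omega$ is not irrational, there is one $k\in\bbZ^d\setminus\{0\}$ with $k\cdot\nu=0$ on a set of positive surface measure. For a polytope this produces a facet parallel to $k$, and for a planar convex domain a boundary segment parallel to $k$. In both cases $\Omega$ has a rational ruling. If $a^0$ lies in the open set from $(iii)$ and $\delta$ is small, the symbol \eqref{1.5} lies in that set with positive probability. Together with $(i)$ this proves $(iv)$.
\end{proof}

\begin{remark}\label{r4.3}
Let $\Omega$ and $a$ be as in Theorem \ref{t1.1}\,$(ii)$. The only obstacle to \eqref{1.4} for the unperturbed symbol is the contribution of the $m_N$ singular values counted in Theorem \ref{t3.2}. The proof of Theorem \ref{t3.3} would give \eqref{1.4} if, for a.e.\ $E$, one knew that $\|(T_N(a)-E)^{-1}\|\le e^{C_EN}$ for some $C_E$ and all large $N$. We have not proved such a bound.
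\end{remark}

\begin{remark}\label{r4.4}
For $d=2$ the symbol \eqref{4.5} shows how large the effect of the shape can be. Since it is even, $\omega_{b^\star}$ is the distribution of its values on $\bbT^2$, which is absolutely continuous in the plane. On a square with sides parallel to the axes, however, $T_N(b^\star)$ is unitarily equivalent to a direct sum of tridiagonal matrices with zero diagonal and off-diagonal entries $(1\pm s)/2$, $-1<s<1$. All of its eigenvalues are then real.
\end{remark}

\appendix
\section{Differentiability of the Ronkin Function}\label{sA}

Let $a\in\cA_\rho$, let $F\subset\bbZ^d$ be a finite set containing $0$, and put $a^t=a+\sum_{k\in F}t_ke^{k\cdot\zeta}$ for $t\in\bbC^F$.

\begin{lemma}\label{lA.1}
Suppose that $R_{a^t}$ fails to be differentiable on $B$ for a set of $t$ that is not null. Then for all $t$ in some nonempty open set there are a connected piece $Y$ of a smooth complex hypersurface in $\{a^t=0\}$ and vectors $v^k\in\bbC^d$ such that
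\begin{equation}
e^{k\cdot\zeta}=v^k\cdot\nabla a^t(\zeta),\quad \zeta\in Y,\ k\in F. \label{A.1}
\end{equation}
\end{lemma}
\begin{proof}
First, if the zero set of $b_\mu$ has zero $(d-1)$-dimensional measure, then $R_b$ is differentiable at $\mu$. Indeed, almost every circle in the direction $\theta_j$ misses this set. The mean of $\ln|b|$ over such a circle is convex in the $j$th real variable and affine near $\mu_j$. Monotone convergence of difference quotients shows that $\partial_jR_b(\mu)$ exists. For a convex function, existence of all partial derivatives implies differentiability.

By Sard's theorem, zero is a regular value of the holomorphic function $a^t$ for a.e.\ $t$. Cover the set of $(\zeta,t)$ with $a^t(\zeta)=0\ne\nabla a^t(\zeta)$ by countably many holomorphic graphs over boxes. Up to a permutation of coordinates, each has the form $\zeta_1=Z(\zeta',t)$, with $\partial_1a^t\ne0$ on it. If zero is a regular value of $a^t$ and $R_{a^t}$ is not differentiable at $\mu$, then on some graph
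\begin{equation}
\Re Z(\mu'+i\theta',t)=\mu_1 \label{A.2}
\end{equation}
for a set of $\theta'$ of positive measure, and hence for all $\theta'$ in the box.

For each graph, the pairs $(\mu',t)$ for which the left-hand side of \eqref{A.2} is constant in $\theta'$ form a real-analytic set. Such a set is a countable union of manifolds. By assumption one of these manifolds has a non-null projection to $\bbC^F$. By Sard's theorem this projection is a submersion at some point. We obtain a smooth map $t\mapsto\mu(t)$ on an open set such that \eqref{A.2} holds identically in $\theta'$ and $t$.

Differentiating \eqref{A.2} in $\theta'$ shows that $\nabla'Z$ is real on $\Re\zeta'=\mu'(t)$. Applying the Wirtinger derivative $\partial/\partial t_k$ then gives
\[
\partial_{t_k}Z=u_1-u'\cdot\nabla'Z,\qquad u=2\,\partial\mu/\partial t_k.
\]
Both sides are holomorphic in $\zeta'$, so the identity extends from $\Re\zeta'=\mu'(t)$ to the whole box. Since $\partial_{t_k}Z=-e^{k\cdot\zeta}/\partial_1a^t$ and $\nabla'Z=-\nabla'a^t/\partial_1a^t$, this is \eqref{A.1} with $v^k=-u$.
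\end{proof}

\begin{lemma}\label{lA.2}
For almost every $a\in\cA_\rho$, and for every $a$ as in Theorem \ref{t1.1}\,$(ii)$, the function $R_{a-E}$ is differentiable on $B$ for a.e.\ $E$.
\end{lemma}
\begin{proof}
Take $F=\{le_j\,|\,0\le l\le d,\ 1\le j\le d\}$. If \eqref{A.1} held, the $d+1$ functions $1,e^{\zeta_j},\dots,e^{d\zeta_j}$ would be linearly dependent on $Y$. Every $\zeta_j$ would then be constant on $Y$, although $\dim Y=d-1\ge1$. So for any $a$, the function $R_{a^t}$ is differentiable for a.e.\ $t$. The first assertion follows by conditioning on $\xi_k$, $k\notin F$, and using Fubini's theorem.

For the second assertion take $F=\{0\}$. We must exclude that, for an open set of $E$, there is $v\in\bbC^d$ with $v\cdot\nabla a=1$ on a hypersurface piece $Y\subset\{a=E\}$. Regard $a$ as a function of $z_j=e^{\zeta_j}$. By the Bertini--Krull theorem (see \cite{Bo08}), $a=p\circ g$ with rational functions $p$ and $g$ such that the numerator of $g-w$ is irreducible for all but finitely many $w\in\bbC$.

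We may arrange that $p(\infty)=\infty$. Then $g$ has no poles on $(\bbC\setminus\{0\})^d$ and is a Laurent polynomial. If $p$ had a finite pole $w_0$, then $g-w_0$ would have no zeros there and would be a monomial. The Newton polytope of $a$ would then lie in a line. Hence $p$ is a polynomial. For generic $w$, the Newton polytope $\Pi$ of $g-w$ is therefore a dilate of that of $a$, and contains $0$ in its interior.

Choose $E$ generic. Then $Y\subset\{g=w\}$ for such a $w$, with $g-w$ irreducible. So $g-w$ divides $p'(w)\,v\cdot\nabla g-1$. The latter has all exponents in $\Pi$, so the quotient is a constant $c$. Comparing coefficients gives $p'(w)\,v\cdot k=c$ at every vertex $k$ of $\Pi$. The vertices affinely span $\bbR^d$, so $p'(w)v=0$. Then $v\cdot\nabla a=0$ on $Y$, a contradiction.
\end{proof}

\section{A Lower Bound for Principal Minors}\label{sB}

The next lemma is a form of the capacity inequalities of \cite{Gu08} and \cite{AO17}. We include the short proof to fix the constants.

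A polynomial is \emph{stable} if it has no zero with all variables in the open upper half-plane. We use three standard facts \cite{Wa11}. The polynomial $\det\sum_jy_jP_j$ is stable if the $P_j\ge0$ have invertible sum. Identifying two variables, differentiating, or giving a variable a real value turns a stable polynomial into a stable one or into zero. A real stable polynomial $\alpha+\beta y+\beta'y'+\gamma yy'$ satisfies $\alpha\gamma\le\beta\beta'$.

\begin{lemma}\label{lB.1}
For every $M\times M$ matrix $G$,
\[
\max_S|\det G_{S,S}|^2\ge e^{-2}\inf_W\det\big(I+M^{-2}(WGW^{-1})(WGW^{-1})^*\big).
\]
Here $W$ runs over positive diagonal matrices, and the empty minor equals $1$.
\end{lemma}
\begin{proof}
Let $t=1/M$, let $g_j$ be the columns of $G$, and put
\[
p(y,y')=\det\sum_j\big(y_je_je_j^*+ty_j'g_jg_j^*\big),\qquad \capa(p)=\inf_{x_j>0}\frac{p(x,tx)}{\prod_jx_j}.
\]
The infimum in the lemma equals $\capa(p)$. The polynomial $p$ is stable and affine in each variable, and its coefficients are nonnegative. Write $p=\alpha+\beta y_1+\beta'y_1'+\gamma y_1y_1'$. The polynomial $\beta+\beta'$ in the remaining variables has the same properties or vanishes. For positive values of those variables,
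\[
\inf_{x_1>0}\Big(\frac\alpha{x_1}+\beta+t\beta'+t\gamma x_1\Big)\le\big(\sqrt\beta+\sqrt{t\beta'}\big)^2\le(1+t)(\beta+\beta').
\]
Thus $\capa(p)\le(1+t)\capa(\beta+\beta')$. After $M$ such steps we are left with the sum of the coefficients of $\prod_{j\notin S}y_j\prod_{j\in S}y_j'$ over all $S$. By the Cauchy--Binet formula,
\[
\capa(p)\le(1+t)^M\sum_St^{|S|}|\det G_{S,S}|^2\le(1+t)^{2M}\max_S|\det G_{S,S}|^2. \qedhere
\]
\end{proof}

\end{document}
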